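\documentclass[10pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sur}{Sur}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\sk}{sk}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
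\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\pD}{{}^{\mathrm p}\!D}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}

\title{The distribution of lattices arising from function fields of arbitrary degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11R58 (primary), 11H06, 14H10, 14F20 (secondary)}
\keywords{Successive minima; Scrollar invariants; Equidistribution; Hurwitz spaces}

\begin{document}

\begin{abstract}
The ring of integers of a degree $n$ extension of $\FF_q(t)$ is a lattice, whose shape is recorded by its successive minima. For every $n\ge 3$, and every fixed finite field whose characteristic is large in terms of $n$, we prove that the shapes of $S_n$-extensions are equidistributed when the extensions are ordered by discriminant. This is the function field analogue, in all degrees, of the theorems of Terr and of Bhargava and H for $n\le 5$. The error term saves a power of the discriminant and is uniform far into the cusp, so we also obtain the density function of successive minima near the balanced point. The main new tool is a Lefschetz theorem for Hurwitz spaces with arbitrary perverse coefficients.
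\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be a degree $n$ extension of $\FF_q(t)$ with constant field $\FF_q$, of characteristic greater than $n$. For $x\in K^\times$, let $|x|$ be the least integral power of $q$ that bounds $x$ at every infinite place, where $|t|=q$. This norm makes the integral closure of $\FF_q[t]$ in $K$ a lattice, with successive minima $1=\lambda_0\le\lambda_1\le\dots\le\lambda_{n-1}$. Write $\lambda_i=q^{e_i}$. If $f\colon C\to\PP^1$ is the cover corresponding to $K$, then
\[
f_*\cO_C=\cO\oplus V_K,\qquad V_K\simeq \cO(-e_1)\oplus\dots\oplus\cO(-e_{n-1}),
\]
where $V_K$ is the kernel of the trace. We call $V_K$ the \emph{shape} of $K$. Its dual is the Tschirnhausen bundle, and the $e_i$ are the scrollar invariants. The absolute discriminant of $K$ is $\Delta=q^d$, where $d$ is the degree of the discriminant divisor on $\PP^1$. We have $\prod_i\lambda_i=\Delta^{1/2}$.

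\begin{question}\label{question}
Fix $n$ and $q$. As $\Delta\to\infty$, how many degree $n$ extensions with Galois group $S_n$ and discriminant $\Delta$ have given successive minima?
\end{question}

\subsection{History}
Over $\mathbb Q$, Terr \cite{Terr} proved that the shapes of cubic fields are equidistributed. Bhargava and H \cite{BH} proved the same for $S_4$- and $S_5$-fields, and equidistribution is expected for $S_n$-fields of every degree. Extending work of Chiche-lapierre, Vemulapalli \cite{Vem} determined the exponent in the number of orders of degree $n\le5$ whose successive minima are close to given powers of the discriminant. Over $\FF_q(t)$, Zhao \cite{Zhao} treated $n=3$. These results rest on the parametrizations of rings of rank at most $5$.

In general degree, Deopurkar and Patel \cite{DP} studied the loci in Hurwitz space with given scrollar invariants and proved that the divisorial one is irreducible. Vakil and Vemulapalli \cite{VV} studied which invariants occur, and asked how often they do. Following Ellenberg, Venkatesh, and Westerland \cite{EVW}, Landesman and Levy \cite{LL1,LL2} counted the $S_n$-extensions of $\FF_q(t)$ for large $q$, by proving homological stability for Hurwitz spaces. Their theorems do not give the distribution of shapes, because the shape depends on the positions of the branch points and not only on the monodromy.

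\subsection{Overview of results}
We answer Question~\ref{question} in every degree, for all shapes with $\lambda_{n-1}/\lambda_1$ at most a small power of $\Delta$, provided that the characteristic is large.

\subsubsection{Definitions}
Fix $n\ge3$ and put $r=n-1$.

\begin{definition}
For even $d$, let $\cV(d)$ be the set of isomorphism classes of vector bundles on $\PP^1$ of rank $r$ and degree $-d/2$. The \emph{skew} $\sk(V)$ is the difference between the largest and smallest degrees of the summands of $V$. The \emph{Haar measure} on $\cV(d)$ is the probability measure $\nu$ with $\nu(V)$ proportional to $1/\#\Aut(V)(\FF_q)$.
\end{definition}

This is the analogue of the invariant measure on the space of shapes of real lattices.

\begin{definition}
Let $\cF(d)$ be the set of isomorphism classes of degree $n$ extensions of $\FF_q(t)$ with geometric Galois group $S_n$ and discriminant $q^d$. Let $\cF(d,V)$ be the subset with $V_K\simeq V$.
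\end{definition}

\subsubsection{Theorem statements}

\begin{theorem}\label{main}
There are $\delta>0$, $p_0$, and $d_0$, depending only on $n$, with the following property. Let $\FF_q$ have characteristic greater than $p_0$, and let $d\ge d_0$ be even. Then every $V\in\cV(d)$ with $\sk(V)\le\delta d$ satisfies
\[
\#\cF(d,V)=\nu(V)\bigl(\#\cF(d)+O_n(q^{(1-\delta)d})\bigr).
\]
Moreover,
\[
\sum_{V\in\cV(d)}\bigl|\#\cF(d,V)-\nu(V)\,\#\cF(d)\bigr|\ll_n q^{(1-\delta)d}.
\]
\end{theorem}

For fixed large $q$ prime to $n!$, we have $\#\cF(d)\asymp q^d$ as $d\to\infty$ through even integers. This is due to Landesman and Levy; see \cite[\S1.2]{LL2}, including the remark there on the discriminant over $\PP^1$. Their result is not used in the proof of Theorem~\ref{main}. Together with that theorem, and after enlarging $p_0$, it gives the following two corollaries.

\begin{corollary}\label{equi}
For fixed $q$ of characteristic greater than $p_0$, the shapes of $S_n$-extensions of $\FF_q(t)$ are equidistributed. The total variation distance between $\nu$ and the distribution of $V_K$ on $\cF(d)$ is $O(\Delta^{-\delta})$.
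\end{corollary}

\begin{corollary}\label{density}
Fix such a $q$ and let $\Delta=q^d$, with $d$ large and even. Let $p_1\le\dots\le p_{n-1}$ lie in $\frac1d\mathbb Z$, with $\sum_ip_i=1/2$ and $p_{n-1}-p_1\le\delta$. Then
\[
\#\{K\in\cF(d)\mid \lambda_i=\Delta^{p_i}\text{ for }1\le i<n\}\asymp_{n,q}\Delta^{1-\sum_{i<j}(p_j-p_i)}.
\]
\end{corollary}

For Corollary~\ref{density}, note that $\dim\Aut(V)=r^2+\sum_{i<j}\max\{0,e_j-e_i-1\}$.

Theorem~\ref{main} comes from a geometric statement. Let $Y_V$ be the scheme of commutative $\cO$-algebra structures on $\cO\oplus V$ that have unit $(1,0)$, trace zero on $V$, and smooth spectrum.

\begin{theorem}\label{cohom}
There is $\delta'>0$, depending only on $n$, such that the following holds when the characteristic $p$ and the even integer $d$ are large in terms of $n$. If $V,V'\in\cV(d)$ have skew at most $\delta'd$, then there are Frobenius-equivariant isomorphisms
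\[
H^i_c(Y_{V,\overline\FF_p},\Ql)\simeq H^i_c(Y_{V',\overline\FF_p},\Ql)\qquad\text{for all } i\ge2(d+r^2)-\delta'd.
\]
\end{theorem}

\subsubsection{Observations}
The exponent $1-\sum_{i<j}(p_j-p_i)$ is the one found in \cite{Vem} near the balanced point for $n=3,4,5$, after maximizing over the coordinates of the resolvent ring. Thus over $\FF_q(t)$ this formula holds for maximal orders in every degree. We make no claim about the density function far from the balanced point, or about number fields.

Corollary~\ref{equi} also gives explicit constants. For example, by Siegel's mass formula \cite{HN}, the proportion of $K\in\cF(d)$ with $\lambda_1=\dots=\lambda_{n-1}$ tends to $\prod_{i=1}^{n-2}(1-q^{-i})$ as $d\to\infty$ through multiples of $2(n-1)$.

\subsubsection{Sketch of proof}
As in \cite{EVW,SS}, we combine the vanishing of cohomology in a linear range with an exponential bound on Betti numbers. Join two bundles by a family over $\Aff^1$, and push an Artin--Schreier sheaf forward to the stack of bundles. Theorem~\ref{cohom} amounts to saying that the resulting complex $\cC$, pulled back to Hurwitz space, has no cohomology in low degrees. We compactify Hurwitz space by allowing nonmaximal orders, and use four facts.
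\begin{enumerate}
\item Deep in the cusp, $\cC$ has no stalks in low degrees (Section~\ref{sec:cusp}). So only bundles of moderate skew matter.
\item The ring structures on a given bundle with a given discriminant form an affine scheme. Artin's vanishing theorem then gives one degree of vanishing for each point of $\PP^1$ at which the ring is local and highly singular (Section~\ref{sec:moduli}).
\item With arbitrary perverse coefficients, the low degree cohomology of Hurwitz space is detected on the locus of rings having linearly many such points (Section~\ref{sec:lef}).
\item Near that locus, the map to the stack of bundles is transverse to the boundary outside a set of large codimension (Section~\ref{sec:move}).
\end{enumerate}
Fact (3) is the heart of the paper. Conditions on the discriminant can force branch points to collide, but they cannot force all $n$ sheets to meet. Nor can they avoid the boundary divisors of reducible covers, along which transversality fails. We achieve both by using Keel's theorem \cite{Keel} that cotangent line classes are semiample in positive characteristic.

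Some of the ingredients have precedents. The passage from one degree of vanishing to a linear range resembles results of Ellenberg and Shusterman \cite{ES} and of Ma \cite{Ma} on braided vector spaces. Traces of $*$-pushforwards to the stack of bundles were studied by Drinfeld and Wang \cite{DW}. The tangent space argument behind (4) follows the method of Biswas, Heu, and Hurtubise \cite{BHH} and of Landesman and Litt \cite{LLitt}.

\section{Setup}\label{sec:setup}

From now on, implicit constants and the meaning of ``large'' depend only on $n$. We assume $p>n!$. Until Section~\ref{sec:count} we work over $\kappa=\overline\FF_p$, unless we say otherwise. A \emph{trait} is the spectrum of a complete discrete valuation ring $O$ with algebraically closed residue field. We freely replace $O$ by finite extensions. When working near a point of $\PP^1$, we write $t$ for a local coordinate there.

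\subsection{Bundles}
Let $\Bun$ be the stack of bundles on $\PP^1$ of rank $r$ and degree $-d/2$. It is smooth of dimension $-r^2$. The stratum of a bundle $V$ is the classifying stack of the connected group $\Aut(V)$. It has codimension $h^1(\End V)$, and
\[
h^1(\End V)\ge\sk(V)-1,\qquad \dim\Aut(V)=r^2+h^1(\End V)\le r^2(\sk(V)+1).
\]
Write $V=\bigoplus\cO(v_i)$ with $v_1\le\dots\le v_r$, and put
\[
\Sigma_V=H^1(\End V)=\bigoplus_{i<j}H^1(\cO(v_i-v_j)).
\]
Taking \v Cech representatives as the entries of a triangular transition matrix gives a family of bundles $E_\xi\supset\cO(v_1)$, for $\xi\in\Sigma_V$, with $E_0=V$. The map $\Sigma_V\to\Bun$ is smooth at the origin. It is invariant under a $\Gm$-action contracting $\Sigma_V$ to the origin, so it is smooth everywhere.

\subsection{Perverse amplitude}
All complexes are constructible, with coefficients in $\Ql$. We write $D^{\ge e}$ and $\pD^{\ge e}$ for the complexes in ordinary and perverse degrees at least $e$. A local system on a smooth variety of dimension $e$ lies in $\pD^{\ge e}$. We use the following facts \cite[\S\S2.2, 4.1, 4.2]{BBD}.
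\begin{itemize}
\item[(P1)] If $g$ has fibers of dimension at most $b$, then $Rg_*$ sends $\pD^{\ge e}$ to $\pD^{\ge e-b}$. If $i$ is an immersion, then $i^!$ preserves $\pD^{\ge e}$.
\item[(P2)] (Artin) If $g$ is affine, then $Rg_!$ preserves $\pD^{\ge e}$.
\item[(P3)] Smooth pullback of relative dimension $b$ sends $\pD^{\ge e}$ to $\pD^{\ge e+b}$. Restriction to the zero locus of a function sends $\pD^{\ge e}$ to $\pD^{\ge e-1}$. Under external products the lower bounds add.
\item[(P4)] A complex in $D^{\ge0}$ lies in $\pD^{\ge0}$. It lies in $\pD^{\ge1}$ if its zeroth cohomology sheaf has no nonzero section supported at a closed point.
\item[(P5)] A complex in $\pD^{\ge e}$ whose support has dimension at most $b$ lies in $D^{\ge e-b}$.
\end{itemize}

\section{The moduli of rank $n$ rings}\label{sec:moduli}

In this section we compactify Hurwitz space, describe the compactification locally, and prove the local estimate that drives the argument.

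\subsection{The compactification}
A \emph{rank $n$ ring} is a commutative $\cO_{\PP^1}$-algebra $A$ that is locally free of rank $n$. It is \emph{nondegenerate} if its discriminant is nonzero, and \emph{maximal} if its spectrum is smooth. It is \emph{local at $x$} if its fiber at $x$ is a local ring. The \emph{monodromy} of a nondegenerate ring is the Galois group of its generic fiber.

Let $\cM=\cM_d$ be the stack of nondegenerate rank $n$ rings whose discriminant has degree $d$. The discriminant divisor and the kernel of the trace give maps
\[
\disc\colon\cM\to\PP^d,\qquad \Phi\colon\cM\to\Bun.
\]
Let $j\colon\cH\to\cM$ be the open substack of maximal rings, let $\cR$ be its closure, and let $\cH^*\subset\cH$ be the locus with monodromy $S_n$. Put
\[
\cK=Rj_*\Ql.
\]
Thus $Y_V$ is the fiber of $\cH\to\Bun$ over $V$. This compactification was introduced by Deopurkar \cite{Deo}. We recall the proofs of the properties we need.

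\begin{lemma}\label{proper}
Over $\mathbb Z[1/n!]$, the stack $\cM$ is a proper Deligne--Mumford stack, and the locus with monodromy $S_n$ is open. The substack $\cH$ is smooth of relative dimension $d$ and is quasi-finite over $\PP^d$.
\end{lemma}

\begin{proof}
A nondegenerate ring is reduced, so its summands have degree at most $0$. Hence only finitely many bundles occur, and $\cM$ is of finite type. There are no infinitesimal automorphisms because the rings are generically \'etale.

Given a ring over the generic point of a trait, extend its discriminant to a relative divisor $D\subset\PP^1_O$. By Abhyankar's lemma and purity, after enlarging $O$ the ring extends uniquely to an \'etale algebra off $D$. It is then defined away from finitely many closed points of a regular surface. It therefore has a unique locally free extension, whose discriminant is $D$. This proves properness.

The monodromy group is constructible and can only shrink under specialization, which gives openness. The normal sheaf of a smooth cover is torsion of length $d$, which gives smoothness. Finally, there are finitely many tame covers of degree $n$ with a given branch locus.
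\end{proof}

In particular, $\cK\in\pD^{\ge d}$ by (P1).

\subsection{The local product structure}
Let $z\in\cM(\kappa)$ correspond to a ring $A$ with discriminant $D=\sum a_xx$, and let $T$ be the fiber of $\disc$ through $z$. For $x$ in the support of $D$, let $S_x$ be the spectrum of the universal deformation ring of the $\kappa[[t]]$-algebra $\widehat A_x$. Let $H_x\subset S_x$ be the locus of smooth deformations and $R_x$ its closure. Let $T_x\subset S_x$ be the locus where the discriminant remains $a_xx$.

\begin{lemma}\label{product}\leavevmode
\begin{enumerate}
\item The completion of $\cM$ at $z$ is the completed product of the $S_x$. A point lies in $\cH$ (resp.\ $T$) exactly when each of its projections lies in $H_x$ (resp.\ $T_x$).
\item For each $x$ there are $0\le s_x<n$ and $z_x\in\cM_{a_x+s_x}$, agreeing with $A$ formally at $x$, at which the completion of $\cM_{a_x+s_x}$ is $S_x$ times a smooth factor of dimension $s_x$. If $R_x$ is nonempty, it has dimension $a_x$ and its generic points have squarefree discriminant.
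\item Put $s=\sum s_x$. The point $(z,0)\in\cM\times\Aff^s$ and the point $(z_x)\in\prod_x\cM_{a_x+s_x}$ have a common \'etale neighborhood, inducing to first order the isomorphism from \textup{(1)} and \textup{(2)}. As sets, it identifies $\cH\times\Aff^s$ with the product of the maximal loci, and $T\times\{0\}$ with the product of the fibers of $\disc$.
\end{enumerate}
\end{lemma}

\begin{proof}
Away from $D$ the ring is \'etale and so deforms uniquely. Formal gluing gives (1).

The algebra $\widehat A_x[1/t]$ is a product of Kummer extensions. Take the corresponding union of cyclic covers of $\PP^1$, branched at $x$ and at one more point, and replace its completion at $x$ by the order $\widehat A_x$. This defines $z_x$. The second branch point contributes a smooth factor, which is finite over the space of local discriminants. The remaining claims in (2) follow from Lemma~\ref{proper}.

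Part (3) is Artin approximation \cite{Artin}, applied to the formal isomorphism together with the finitely many ideals that it matches.
\end{proof}

Let $\mult(D)$ be the degree of the multiple part of $D$, that is, $d$ minus the number of simple points of $D$. This function is upper semicontinuous. Since $T_x$ is a point when $a_x=1$, Lemma~\ref{product} gives
\begin{equation}\label{fiberdim}
\dim\bigl(\cR\cap\disc^{-1}(D)\bigr)\le\mult(D).
\end{equation}

\begin{lemma}\label{local}
Suppose that $A$ is local at $x$.
\begin{enumerate}
\item The rings that are local at $x$ form an open and closed subset of $T$.
\item Every point of $\Spec\widehat\cO_{\cM,z}$ whose projection to $S_x$ has squarefree discriminant has geometric monodromy $S_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Being local is a closed condition. For openness, take a trait in $T$ with fraction field $F$, and let $B$ be the resulting $O[[t]]$-algebra. It is \'etale away from $t=0$, so $B[1/t]$ is a product of Kummer extensions. A nontrivial idempotent in the generic fiber at $t=0$ lifts to $B\otimes F[[t]]$. The lift lies in $B[1/t]$, since Kummer extensions stay connected over $F((t))$. It therefore lies in $B$, and the special fiber is not local at $x$.

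(2) Join the point to $z$ by a trait and define $B$ in the same way. Its discriminant has valuation at most $1$ at each height one prime of $O[[t]]$, so $B$ is normal. It is also local, so it is a domain and has transitive Galois group. By purity this group is generated by inertia at height one primes, hence by transpositions. So it is $S_n$. The same holds after every finite extension of $O$.
\end{proof}

\subsection{Each highly singular local point gives one degree of vanishing}

\begin{lemma}\label{gain}
Fix $a\ge3n^2$, and let $p$ be large in terms of $a$ and $n$. If $A$ is local at $x$ and $a_x=a$, then the restriction of $\cK$ to the fiber of $\disc$ through $z_x$ lies in $\pD^{\ge1}$ near $z_x$.
\end{lemma}

\begin{proof}
We work in $\cM_{d'}$, where $d'=a+s_x<a+n$. The zeroth cohomology sheaf of $\cK$ is the pushforward of $\Ql$ from the normalization $\widetilde\cR$ of $\cR$. By (P4), it suffices to prove the following. A point of $\widetilde\cR$ whose ring is local at a point $x$ of discriminant multiplicity $a$ is never isolated in its fiber over $\PP^{d'}$. Only finitely many $d'$ are involved. Closure and normalization commute with reduction modulo almost all primes, and the counterexamples form a constructible set. So we may work over $\mathbb C$.

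Suppose such a point is isolated. In an \'etale chart it has a small connected analytic neighborhood $U$ that is finite over a product of symmetric powers of disjoint discs. Over the squarefree divisors, $U$ is a covering space. Take a point of this covering space, and let $\tau_1,\dots,\tau_a$ be the monodromy transpositions in the disc around $x$.

These generate $S_n$. Otherwise they preserve a nonempty proper set of sheets. The corresponding idempotent is defined near the boundary of the disc for all points of $U$, and it extends across the disc over an open subset of $U$. Its negative Laurent coefficients then vanish on all of $U$, which contradicts locality at $x$.

We next use a standard braid argument (compare the appendix of \cite{FV}). Since $a>6\binom n2$, some transposition occurs seven times. Move six copies to the front by braid moves. The remaining entries still generate $S_n$. An adjacent pair $(\tau,\tau)$ has product $1$, so braid moves can conjugate it by any other entry without changing the rest of the tuple. We may therefore assume that the tuple begins with
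\[
(12),(12),(13),(13),(23),(23).
\]

Choose a small disc containing these six branch points, with coordinate $t$. For general $\alpha\in\mathbb C^3$ and small $\eta\ne0$, the curve
\[
(y-\alpha_1t)(y-\alpha_2t)(y-\alpha_3t)=\eta
\]
is a connected triple cover with six simple branch points and trivial monodromy at infinity. By Clebsch's theorem, all such covers have braid equivalent monodromy. So by moving the six points we reach a point of $U$ whose first three sheets over the small disc are this curve.

Let $\eta\to0$, keeping the other branch points fixed. As $U$ is proper over the base, we obtain a limit in $U$. Its discriminant and its normalization do not depend on $\alpha$. Near $t=0$, its first three sheets form the order
\[
\cO\cdot(1,1,1)+\cO\cdot t\alpha+t^2\cO^3\subset\cO^3.
\]
This order determines the line spanned by $\alpha$ modulo $(1,1,1)$. The normalization has finitely many automorphisms, so we have found infinitely many points of $U$ in one fiber. This is a contradiction.
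\end{proof}

\section{A Lefschetz theorem for Hurwitz spaces}\label{sec:lef}

\subsection{Theorem statement}

\begin{theorem}\label{lefschetz}
Let $x_1,\dots,x_k\in\PP^1$, and let $L\subset\PP^d$ be a linear subspace of codimension $c$. Let $\Lambda\subset\cM$ be the closed locus of rings that have discriminant in $L$ and are local at every $x_i$. Let $j_0\colon\cH^*\to\cM$ be the inclusion. For every $\cG\in\pD^{\ge e}(\cH^*)$, the restriction map
\[
H^i(\cH^*,\cG)\longrightarrow H^i(\Lambda,Rj_{0*}\cG)
\]
is injective for $i\le e-c-2^nk$, and bijective for $i<e-c-2^nk$.
\end{theorem}

The proof uses the following theorem. Here $\psi$ is the cotangent line at the last marked point, that is, the relative log dualizing sheaf of the universal curve $\overline M_{g,N}\to\overline M_{g,N-1}$.

\begin{theorem}[Keel {\cite[Theorem 0.4]{Keel}}]\label{keel}
In positive characteristic, $\psi$ is semiample on $\overline M_{g,N}$, and its exceptional locus is contained in the boundary.
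\end{theorem}

Thus a power of $\psi$ defines a morphism to projective space that is quasi-finite on $M_{g,N}$.

\subsection{Proof of Theorem~\ref{lefschetz}}
We must show that $H^i_c(\cM\setminus\Lambda,Rj_{0*}\cG)=0$ for $i\le e-c-2^nk$. The plan is to cover a modification of $\cM\setminus\Lambda$ by few open sets, each of which is proper over an affine space.

\subsubsection{Reduction to a family with marked points}
For $C\in\cH^*$ and $1\le b\le n-1$, let $C_b\to\PP^1$ be the smooth cover associated with the action of $S_n$ on $b$-element subsets. It is connected, and it has the same branch locus as $C$.

The desired vanishing is preserved by extensions and direct summands. We use Noetherian induction on the support of $\cG$, by means of (P1) and the triangles $i_*i^!\cG\to\cG\to Ru_*u^*\cG$ for complementary closed and open immersions $i,u$. This reduces us to the case where $\cG$ is the $*$-pushforward of some $\cG_1\in\pD^{\ge e}(S)$, with $S$ an irreducible variety quasi-finite over $\cH^*$. We are free to shrink $S$, and to replace it by a finite \'etale or radicial cover. So any finite amount of data over the geometric generic point of $S$ may be spread out over $S$. We arrange the following.
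\begin{itemize}
\item The $C_b$ form smooth families over $S$, with constant ramification over each $x_i$.
\item The unramified points of the $C_b$ over $x_i$ are given by sections. Call this set of sections $P_i$. It has at most $2^n$ elements.
\item There are two further points $x',x''\in\PP^1$ over which every $C_b$ is unramified, with fibers given by sections.
\end{itemize}

For $\sigma\in P_i$ lying on $C_b$, mark the fibers over $x'$ and $x''$, and then mark $\sigma$. This gives a map from $S$ to some $M_{g,N}$. The marked curve determines its map to $\PP^1$, because we know two fibers and one more value. It thus determines the branch locus. So $S\to M_{g,N}$ is quasi-finite.

After one more replacement, $S$ is a dense open subset of a normal projective variety $X$ on which the maps to $\cM$ and to all these stacks of stable curves extend. Let $\iota\colon S\to X$ be the inclusion, and let $X'$ be the preimage of $\cM\setminus\Lambda$. Since $X\to\cM$ is proper, it suffices to prove
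\begin{equation}\label{goal}
H^i_c(X',R\iota_*\cG_1)=0\qquad\text{for } i\le e-c-2^nk.
\end{equation}

\subsubsection{Cotangent lines detect idempotents}
For $\sigma\in P_i$, let $\psi_\sigma$ be the pullback of $\psi$ to $X$. If $t$ is a coordinate at $x_i$, the value of $dt$ at $\sigma$ is a nowhere vanishing section $s_\sigma$ of $\psi_\sigma$ on $S$.

\begin{lemma}\label{detect}
Each $s_\sigma$ extends to a regular section on $X$. The ring attached to a point of $X$ is local at $x_i$ if and only if $s_\sigma$ vanishes at that point for every $\sigma\in P_i$.
\end{lemma}

\begin{proof}
As $X$ is normal, both claims can be checked on traits in $X$ with generic point in $S$. Fix such a trait. Let $f\colon\mathfrak C\to\PP^1_O$ be the stable marked map extending $C_b\to\PP^1$ \cite{AO}, with the markings above. It factors through the normalization $\mathfrak N$ of $\PP^1_O$ in $C_b$.

Consider a component of the special fiber on which $f$ is nonconstant. A point of it over $x'$ lies on the Cartier divisor $f^{-1}(x')$, hence on a marked section or on a contracted component. The same holds over $x''$. So the component has at least two special points, and at least three if $\sigma$ meets it. It follows that stabilizing the marked curve contracts only rational components with exactly two special points, and changes nothing near $\sigma$. Hence $\psi_\sigma$ restricts to the cotangent line of $\mathfrak C$ along $\sigma$. The section $s_\sigma=f^*dt$ is therefore integral. It is a unit exactly when $f$ is \'etale at the specialization of $\sigma$.

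Let $B$ be the $O[[t]]$-algebra obtained by completing our family of rank $n$ rings at $x_i$. It is Cohen--Macaulay and regular in codimension one, so it is normal. If $f$ is \'etale at the specialization of $\sigma$, then a $b$-element set of sheets is defined over the fraction field of $O[[t]]$. The corresponding idempotent is integral, so $B$ is not local.

Conversely, an idempotent of $B$ of rank $b$, with $0<b<n$, gives a factor $O[[t]]$ of the completion of $\mathfrak N$. Its restriction to $t=0$ is one of the sections $\sigma\in P_i$. Then $\mathfrak N$ is smooth at the specialization of $\sigma$, and no other marked section passes through that point. By uniqueness of the stable model, $\mathfrak C\to\mathfrak N$ is an isomorphism there. So $f$ is \'etale there.
\end{proof}

\subsubsection{Conclusion}
By Lemma~\ref{detect}, $X'$ is the union of the open sets $\{s_\sigma\ne0\}$ and the nonvanishing loci of the $c$ linear forms defining $L$. There are at most $c+2^nk$ of these sets.

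Each has a proper map to an affine space that is quasi-finite on its intersection with $S$. For a linear form we use $\disc$. For $s_\sigma$ we use Theorem~\ref{keel}: a power of $s_\sigma$ is a hyperplane section for the morphism defined by the same power of $\psi_\sigma$.

An intersection $U$ of these open sets is closed in their product. So it also has a proper map to an affine space $\Aff^M$, whose restriction $g$ to $U\cap S$ is quasi-finite. By (P1) and (P2),
\[
H^i_c(U,R\iota_*\cG_1)=H^i_c(\Aff^M,Rg_*\cG_1)=0\qquad\text{for } i<e.
\]
The Mayer--Vietoris spectral sequence for compact supports now gives \eqref{goal}. \qed

\section{Moving branch points}\label{sec:move}

In this section we show that moving the simple branch points usually deforms the shape in every direction. Put $\varepsilon=1/(10r^4)$.

\subsection{The derivative of the shape}
Let $A=\cO\oplus V$ be nondegenerate. The derivation $d/dt$ extends to the generic fiber of $A$ and gives a meromorphic connection $\nabla$ on $V$. If $A$ is maximal, then $\nabla$ has simple poles. At a simple point $x$ of the discriminant, the residue is $P_x/2$, where $P_x$ is the projector onto the line spanned by $\sqrt t$.

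Translate the formal germ of $A$ at a branch point $x$ by $\epsilon$, where $\epsilon^2=0$, and leave the other germs fixed. On the punctured disc the two rings are identified by $\nabla$. So the lattice $\widehat V_x$ is replaced by $(1-\epsilon\nabla_{d/dt})\widehat V_x$. The Kodaira--Spencer class in $H^1(\End V)$ is therefore represented, up to sign, by the polar part of $\nabla_{d/dt}$ at $x$. The same holds for any bundle built from $V$ whose lattice at $x$ is carried along with the germ.

\begin{definition}
A point of $\cM(\kappa)$ is \emph{regular} if it has monodromy $S_n$ and no nonzero $\theta\in H^0(\End V\otimes\omega_{\PP^1})$ satisfies $\Tr(\theta(x)P_x)=0$ at every simple point $x$ of the discriminant.
\end{definition}

By Serre duality, the second condition says that the motions of the simple points span $H^1(\End V)$.

\begin{lemma}\label{basechange}
Let $\cC$ be a complex on $\Bun$. In a neighborhood of any regular point, $\Phi|_\cH$ is smooth and the natural map $\cK\otimes\Phi^*\cC\to Rj_*j^*\Phi^*\cC$ is an isomorphism.
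\end{lemma}

\begin{proof}
Use the chart of Lemma~\ref{product}(3). Write the product there as $S\times S'$, where $S'$ collects the factors of the simple points. Near our point $S'$ is smooth, and the maximal locus is $S^\circ\times S'$ for an open subset $S^\circ\subset S$. Regularity says that the map from the chart to $S\times\Bun$ is smooth. This gives the first claim. By smooth base change, the second reduces to the K\"unneth formula for $S^\circ\times\Bun\to S\times\Bun$.
\end{proof}

\subsection{Most points are regular}

\begin{proposition}\label{critical}
Let $p$ and $d$ be large. Consider the points of $\cM$ that have monodromy $S_n$, are not regular, and have discriminant $D$ with $\mult(D)\le\varepsilon d$. Their discriminants lie in a closed subset of $\PP^d$ of dimension at most $d-2\varepsilon d$.
\end{proposition}

Let $A=\cO\oplus V$ have monodromy $S_n$ and $\mult(D)\le\varepsilon d$. Let $\cO\oplus\widetilde V$ be its normalization, with reduced branch divisor $B$. Let $X\subset B$ be the set of simple points of $D$, so that $\#X\ge(1-\varepsilon)d$. Define
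\[
\cE=\ker\Bigl(\End\widetilde V\longrightarrow\bigoplus_{x\in X}\kappa\Bigr),\qquad\theta\longmapsto\bigl(\Tr(\theta(x)P_x)\bigr)_x.
\]
Since $\Tr([P_x,\theta]P_x)=0$, the connection induced on $\cE$ again has simple poles along $B$.

\begin{lemma}\label{flat}
If $p$ and $d$ are large, every nonzero $\nabla$-stable subbundle $M\subset\cE$ has $\deg M<-d/3$.
\end{lemma}

\begin{proof}
Suppose $\deg M\ge-d/3$. Let $\rho$ be the standard representation of $S_n$ over $\kappa$, and let $\fg=\End\rho=\Sym^2\rho\oplus\wedge^2\rho$. This representation is multiplicity free. Let $\widetilde C$ be the Galois closure. The pullback of $\cE$ to $\widetilde C$ is a subsheaf of $\fg\otimes\cO_{\widetilde C}(B)$, where $B$ is pulled back to $\widetilde C$, and $\nabla$ becomes the trivial connection.

\emph{Step 1: $M$ comes from a subrepresentation of $\fg$.} The generic fiber of $M$ spans a subspace of $\fg\otimes\kappa(\widetilde C)$. The associated map to a Grassmannian has degree at most $n!(r^2d-\deg M)=O(d)$. So each entry of the reduced echelon basis of this subspace is a function of degree $O(d)$ on $\widetilde C$. The subspace is stable under $d/dt$, so each entry has derivative zero. It thus equals $h^p$ for a function $h$ of degree $O(d/p)$.

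By Riemann's inequality, the field $\kappa(t,h)$ has genus $O(d/p)$. On the other hand, a transposition acts nontrivially on every transitive $S_n$-set with more than one element. So every intermediate field other than $\kappa(t)$ is ramified at all points of $X$, and has genus at least $\#X/2-n!$. For large $p$ and $d$ this forces $h\in\kappa(t)$. The subspace is therefore stable under the action of $S_n$ on $\fg$ alone. As $\fg$ is multiplicity free, the subspace is $\fm\otimes\kappa(\widetilde C)$ for a nonzero subrepresentation $\fm\subset\fg$.

\emph{Step 2: computing the degree.} We have $\deg M=-\sum_{x\in B}v_x$, where $v_x$ is the $t$-adic valuation of the determinant of a local basis of $M$ with respect to a basis of $\fm$. In all cases $v_x\ge-r^2$.

Let $x\in X$ have inertia $\tau$. Write $\rho=\rho^\tau\oplus l$, with $l$ the sign line. Then $P_x$ corresponds to $P_\tau=(1-\tau)/2$. The completions of $\widetilde V$ and $\End\widetilde V$ are
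\[
\rho^\tau[[t]]\oplus t^{1/2}l[[t]]\qquad\text{and}\qquad \fg^\tau[[t]]\oplus t^{1/2}\fg_+[[t]]\oplus t^{-1/2}\fg_-[[t]],
\]
where $\fg_+=\Hom(\rho^\tau,l)$ and $\fg_-=\Hom(l,\rho^\tau)$. Let $\fm^-$ be the $(-1)$-eigenspace of $\tau$ in $\fm$. Let $\chi=0$ if $\fm$ is orthogonal to $P_\tau$ under the trace form, and $\chi=1$ otherwise. Then
\[
v_x=\chi+\tfrac12\dim\fm^--\dim(\fm\cap\fg_-).
\]

Every irreducible constituent of $\fg$ is symmetric or antisymmetric, so $\fm$ is stable under taking transposes. Hence $\dim(\fm\cap\fg_+)=\dim(\fm\cap\fg_-)$, and $v_x\ge0$. If $v_x=0$, then $\fm$ is orthogonal to $P_\tau$ and is stable under $[P_\tau,\,\cdot\,]$. By conjugation this holds for every transposition, so $\fm^\perp$ contains the Lie algebra generated by the $P_\tau$. The $P_\tau$ span the symmetric endomorphisms, whose commutators span the antisymmetric ones. So $\fm=0$, which is false.

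Thus $v_x\ge1/2$ on $X$, and $\deg M\le-(1-\varepsilon)d/2+r^2\varepsilon d<-d/3$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{critical}]
Write $\cE=\bigoplus_{i=1}^{r^2}\cO(b_i)$ with $b_1\ge b_2\ge\cdots$. The quotient $\widetilde V/V$ has length at most $\varepsilon d$ and is supported away from $X$. So a section $\theta$ violating regularity shows that $b_1\ge-\varepsilon d$.

Put $\gamma=\lceil2\varepsilon d\rceil$. Let $M$ be the sum of the summands before the first gap $b_i-b_{i+1}>\gamma$, or all of $\cE$ if there is no such gap. For large $d$,
\[
\deg M\ge-r^2(\varepsilon d+r^2\gamma)\ge-d/3.
\]
By Lemma~\ref{flat}, $M$ is not $\nabla$-stable. So there are $i,i'$ with $b=b_i-b_{i'}>\gamma$ for which the component
\[
\beta\colon\cO(b_i)\longrightarrow\cO(b_{i'})\otimes\omega_{\PP^1}(B)
\]
of $\nabla$ is nonzero. This component is $\cO$-linear. It is a rational section of $\cO(-b-2)$ with simple poles, so it has at least $b+2$ poles.

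Consider the Hurwitz space of covers with labeled branch points and the same ramification types as the normalization of $A$. It is \'etale over the configuration space of $\#B$ points, and $\cE$ forms a family over it. In the summand $H^1(\cO(-b))$ of $H^1(\End\cE)$, the motion of a branch point gives the polar part of $\beta$ at that point. Nonzero polar parts at any $b-1$ distinct points span this summand, since $H^1(\cO(-1))=0$. So the Kodaira--Spencer map has rank at least $b-1\ge\gamma$.

This map vanishes on the tangent space of the reduced locus where $\cE$ has its given splitting type. Our cover therefore lies only on components of that locus of dimension at most $\#B-\gamma$. The divisor $D$ is determined by $B$, by at most $d-\#B$ further points, and by discrete data. There are finitely many choices of all the discrete data, and the proposition follows.
\end{proof}

\begin{lemma}\label{fullmonodromy}
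A maximal ring $\cO\oplus V$ with $\mult(D)\le\varepsilon d$ and $\sk(V)\le\varepsilon d$, where $d>0$, has monodromy $S_n$.
\end{lemma}

\begin{proof}
Otherwise the transpositions in the monodromy group generate an intransitive normal subgroup. Its orbits define a subring of rank at least $2$ that is unramified at the simple points of $D$. The discriminant of this subring has degree at most $\varepsilon d$, so $V$ has a summand of degree at least $-\varepsilon d/2$. But all summands of $V$ have degree at most $-d/(2r)+\varepsilon d<-\varepsilon d/2$.
\end{proof}

\section{A test complex on the stack of bundles}\label{sec:cusp}

Let $\pi\colon\Aff^1\to\Bun$ be a family of bundles $V_s$, all of skew at most $w$. Their summands have degrees in $[\mu-w,\mu+w]$, where $\mu=-d/(2r)$. Let $\cL$ be a nontrivial Artin--Schreier sheaf on $\Aff^1$. We use the same letter for its pullbacks. Put
\[
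\cC=R\pi_*\cL\in D^{\ge0}(\Bun).
\]

\subsection{The cusp}
For a bundle $W$ of rank $r-1$, put $h(W)=\chi(V_s^\vee\otimes W)$. Let $\Sur(W)$ be the scheme of pairs $(s,\beta)$ with $\beta\colon V_s\to W$ surjective.

\begin{lemma}\label{sur}
Let $y\ge0$ be an integer. If all summands of $W$ have degree at least $\mu+w+y$, then $H^i_c(\Sur(W),\cL)=0$ for $i>2h(W)+2-y$.
\end{lemma}

\begin{proof}
Write $h=h(W)$. The scheme of all pairs $(s,\beta)$ is a vector bundle of rank $h$ over $\Aff^1$. This settles the case $y=0$, and we induct on $y$. The compactly supported cohomology of this vector bundle with coefficients in $\cL$ vanishes. So it suffices to show that the nonsurjective locus has no compactly supported cohomology above degree $2h+1-y$.

The subsheaves $W_1\subset W$ of colength $b$ form a variety of dimension $(r-1)b$. They satisfy $h(W_1)=h-rb$, and their summands have degree at least $\mu+w+y-b$. For $1\le b\le y$, the locus where $\beta$ has cokernel of length $b$ maps to this variety with fibers $\Sur(W_1)$. By induction its cohomology vanishes above degree
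\[
2(r-1)b+2(h-rb)+2-(y-b)=2h+2-y-b.
\]
Every remaining $\beta$ factors through some $W_1$ of colength $y+1$. For these, $H^1(V_s^\vee\otimes W_1)=0$. So the remaining locus has dimension at most $1+(r-1)(y+1)+h-r(y+1)=h-y$.
\end{proof}

\begin{proposition}\label{cusp}
Let $u\ge8r^4(w+1)$. At a bundle $V'$ of skew at least $u$, the stalk of $\cC$ vanishes in degrees less than $u/(4r^2)$.
\end{proposition}

\begin{proof}
Write $V'=\bigoplus\cO(v_i)$ with $v_1\le\dots\le v_r$, and put $z=u/(2r^2)\ge4r^2(w+1)$. The pullback of $\cC$ to $\Sigma_{V'}$ is equivariant for a contracting $\Gm$-action, so its stalk at the origin equals its global cohomology. By smooth base change this is $H^*(\Xi,\cL)$, where
\[
\Xi=\{(\xi,s,\phi)\mid\xi\in\Sigma_{V'},\ s\in\Aff^1,\ \phi\colon V_s\xrightarrow{\sim}E_\xi\}
\]
is smooth of dimension $\dim\Sigma_{V'}+r^2+1$. By Poincar\'e duality, we must show that $H^i_c(\Xi,\cL^{-1})=0$ for $i>2\dim\Xi-z/2$.

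Write $\Sigma_{V'}=\Sigma_1\times\Sigma'$, where $\Sigma_1=\bigoplus_{j>1}H^1(\cO(v_1-v_j))$. The quotient $W_{\xi'}=E_\xi/\cO(v_1)$ depends only on $\xi'\in\Sigma'$, and $\Sigma'$ is a smooth chart of the stack of rank $r-1$ bundles. Let $\Xi'\to\Sigma'$ be the family with fibers $\Sur(W_{\xi'})$. Put $h=h(W_{\xi'})$ and $e'=\dim\Sigma'+h+1$.

The kernel of a surjection $V_s\to W_{\xi'}$ is identified with $\cO(v_1)$ by taking determinants. So $\phi$ determines a point of $\Xi'\times\Gm$, and each point of $\Xi'\times\Gm$ determines an extension of $W_{\xi'}$ by $\cO(v_1)$. The linear map $\Sigma_1\to\Ext^1(W_{\xi'},\cO(v_1))$ is surjective, as one sees from the filtration of $W_{\xi'}$. Hence $\Xi\to\Xi'\times\Gm$ is an affine space bundle of rank
\[
\dim\Sigma_1+\chi(W_{\xi'}^\vee(v_1))=\dim\Xi-e'-1.
\]
It remains to show that $H^i_c(\Xi',\cL^{-1})=0$ for $i>2e'-z/2$.

Stratify $\Sigma'$ by the splitting type of $W=W_{\xi'}$. If all summands of $W$ have degree at least $\mu+z$, apply Lemma~\ref{sur} to $\cL^{-1}$ with $y=\lfloor z-w\rfloor\ge z/2$.

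Otherwise, note that $\mu-v_1\ge u/r$, so the slope of $W$ is at least $\mu+2z$. Thus $\sk(W)>z$, and the stratum has codimension at least $z-1$. If $\Sur(W)$ is nonempty, the summands of $W$ have degree at least $\mu-w$, and so $\dim\Sur(W)\le h+1+2r^2w$. The part of $\Xi'$ over this stratum then has dimension at most $e'-z+1+2r^2w\le e'-z/2$.
\end{proof}

\subsection{The main body}
Let $\cC_u$ be the extension by zero of the restriction of $\cC$ to the open substack $\{\sk\le u\}$.

\begin{lemma}\label{body}
Let $T\subset\cM$ be closed, and let $\cG\in\pD^{\ge e}(T)$. Put $e_1=e-2r^2(u+1)$.
\begin{enumerate}
\item We have $\cG\otimes\Phi^*\cC_u\in\pD^{\ge e_1}(T)$.
\item If $T$ lies in a fiber of $\disc$, then $H^i(T,\cG\otimes\Phi^*\cC_u)=0$ for $i<e_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a bundle $V'$, let $\cG_{V'}$ be the extension by zero of the restriction of $\cG$ to the locus with shape $V'$. The cohomology sheaves of $\cC$ lie in nonnegative degrees, and they are constant on strata because the automorphism groups are connected. So it suffices to prove both claims for $\cG_{V'}$, where $\sk(V')\le u$.

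Let $g\colon T'\to T$ be the base change of the point $V'\colon\Spec\kappa\to\Bun$. This is an affine morphism. The point is cut out by $h^1(\End V')$ equations in $\Sigma_{V'}$, which is smooth over $\Bun$ of larger relative dimension. So $g^*\cG\in\pD^{\ge e}$ by (P3), and $Rg_!g^*\cG\in\pD^{\ge e}$ by (P2).

In case (2), $T'$ is a closed subscheme of the scheme of algebra structures on $\cO\oplus V'$ whose discriminant is a nonzero multiple of a fixed binary form. So $T'$ is affine, and $H^i(T,Rg_!g^*\cG)=0$ for $i<e$.

Finally, $Rg_!g^*\cG$ has a filtration with graded pieces $\cG_{V'}\otimes H^b_c(\Aut V')[-b]$. Let $b_0\le2r^2(u+1)$ be the least $b$ that occurs. In the resulting spectral sequence, the lowest nonzero perverse cohomology of $\cG_{V'}$ survives, shifted by $b_0$. So does its lowest nonzero global cohomology. This proves both claims.
\end{proof}

\section{Proof of Theorem~\ref{cohom}}\label{sec:proof}

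\subsection{Setup}
Put
\[
a=3n^2,\quad k=\Bigl\lfloor\frac{\varepsilon d}{a+2^{n+1}+2}\Bigr\rfloor,\quad m=(2^n+1)k,\quad u=\Bigl\lfloor\frac k{8r^2}\Bigr\rfloor-1,\quad w=\Bigl\lfloor\frac u{8r^4}\Bigr\rfloor-1.
\]
For large $d$ we have $w\gg d$ and
\[
ak+2m\le\varepsilon d,\qquad 2r^2(u+1)\le k/4,\qquad 8r^4(w+1)\le u.
\]
Take $p$ large enough for Proposition~\ref{critical}, and for Lemma~\ref{gain} with each multiplicity from $a$ to $a+2^{n+1}+2$. Let $\pi$ and $\cC$ be as in Section~\ref{sec:cusp}, and put $\cY=\cH\times_{\Bun}\Aff^1$.

\begin{proposition}\label{vanishing}
We have $H^i_c(\cY,\cL^{-1})=0$ for $i\ge2(d+r^2)-w$.
\end{proposition}

By Lemmas~\ref{proper} and~\ref{basechange}, the regular points lie in an open substack $\iota\colon\cM^\circ\to\cM$ on which the monodromy is $S_n$ and the conclusions of Lemma~\ref{basechange} hold. Put $\cH^\circ=\cH\cap\cM^\circ$, and let $\cY^\circ\subset\cY$ be its preimage. Then $\cY^\circ$ is smooth of dimension $d+r^2+1$.

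Choose distinct points $x_1,\dots,x_k$. The divisors $D\ge a\sum x_i$ form a projective space of dimension $d-ak$. Those with fewer than $d-ak-m$ distinct points outside $\{x_i\}$ have codimension at least $m+1$. Choose an $m$-dimensional linear subspace $L$ that avoids them. Every $D\in L$ then has the following two properties.
\begin{enumerate}
\item[(a)] We have $\mult(D)\le ak+2m\le\varepsilon d$.
\item[(b)] The multiplicities at the $x_i$ sum to at most $ak+m$. So at least $k/2$ of them are at most $a+2^{n+1}+2$.
\end{enumerate}
Let $\Lambda\subset\cM$ be the locus attached to $L$ and the $x_i$ in Theorem~\ref{lefschetz}. Put
\[
\cG_u=\cK\otimes\Phi^*\cC_u,\qquad \cG'=R\iota_*\iota^*(\cK\otimes\Phi^*\cC).
\]

\subsection{Proof of Proposition~\ref{vanishing}}

\subsubsection{Vanishing on $\Lambda$}
Let $T$ be a fiber of $\Lambda\to L$. By Lemma~\ref{local}(1), it is open and closed in a fiber of $\disc$. By Lemma~\ref{product}(3) and the K\"unneth formula, $\cK|_T$ is \'etale locally an external product indexed by the points of the discriminant. Every factor lies in $\pD^{\ge0}$ by (P4). By (b) and Lemma~\ref{gain}, at least $k/2$ factors lie in $\pD^{\ge1}$. Hence $\cK|_T\in\pD^{\ge k/2}$.

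Lemma~\ref{body}(2) now gives $H^i(T,\cG_u)=0$ for $i<k/4$. By proper base change,
\begin{equation}\label{onLambda}
H^i(\Lambda,\cG_u)=0\qquad\text{for } i<k/4.
\end{equation}

\subsubsection{The bad locus has large codimension near $\Lambda$}
We claim that $\cR\setminus\cM^\circ$ has dimension at most $d-k$ near each point of $\Lambda$.

First consider the points whose monodromy is not $S_n$. Complete at a point of $\Lambda\cap\cR$. By Lemma~\ref{local}(2), such points project to the nonsquarefree locus of $R_{x_i}$ for every $i$. By Lemma~\ref{product}, they form a set of dimension at most $d-k$.

Next consider the points with monodromy $S_n$ that are not regular. By (a), we have $\mult(D)\le\varepsilon d$ near $\Lambda$. Proposition~\ref{critical} and \eqref{fiberdim} bound the dimension of these points by $d-2\varepsilon d+\varepsilon d\le d-k$. This proves the claim.

\subsubsection{Comparing $\cG_u$ and $\cG'$}
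Consider the maps
\[
\cG_u\longrightarrow R\iota_*\iota^*\cG_u\longrightarrow\cG'.
\]
By Lemma~\ref{body}(1), $\cG_u\in\pD^{\ge d-k/4}$. By (P1), the same is true of its local cohomology along $\cM\setminus\cM^\circ$. The latter is supported on $\cR\setminus\cM^\circ$, so by the claim and (P5) it lies in $D^{\ge3k/4}$ near $\Lambda$. Thus the first map has cone in $D^{\ge3k/4-1}$ near $\Lambda$. By Proposition~\ref{cusp}, the second has cone in $D^{\ge u/(4r^2)}$. With \eqref{onLambda} we obtain
\begin{equation}\label{onLambda2}
H^i(\Lambda,\cG')=0\qquad\text{for } i<u/(4r^2).
\end{equation}

\subsubsection{Applying the Lefschetz theorem}
By Lemma~\ref{basechange} and smooth base change, $\cG'$ is the $*$-pushforward of $\cL$ along $\cY^\circ\to\cH^*\to\cM$. The first of these maps has fibers of dimension at most $r^2(w+1)+1$. By (P1), the pushforward of $\cL$ to $\cH^*$ lies in $\pD^{\ge d-r^2w}$. Theorem~\ref{lefschetz} shows that $H^i(\cY^\circ,\cL)$ injects into $H^i(\Lambda,\cG')$ for
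\[
i\le(d-r^2w)-(d-m)-2^nk=k-r^2w.
\]
This includes the range in \eqref{onLambda2}. So $H^i(\cY^\circ,\cL)=0$ for $i<u/(4r^2)$, and in particular for $i\le w+2$. Poincar\'e duality gives the proposition for $\cY^\circ$.

It remains to bound $\cY\setminus\cY^\circ$. The divisors with $\mult(D)>\varepsilon d$ have dimension at most $d-\varepsilon d/2$. By Lemma~\ref{fullmonodromy} and Proposition~\ref{critical}, the image of $\cY\setminus\cY^\circ$ in $\cH$ satisfies the same bound. Hence
\[
\dim(\cY\setminus\cY^\circ)\le d-\varepsilon d/2+r^2(w+1)+1\le d-k,
\]
so this set has no compactly supported cohomology in our range. \qed

\subsection{Comparing two bundles}

\begin{proof}[Proof of Theorem~\ref{cohom}]
Choose $\delta'>0$ with $\delta'd\le w$ for all large $d$. Suppose $2\le\sk(V_0)\le w$. Write $V_0=\cO(b)\oplus\cO(b')\oplus U$, where $b$ is the smallest degree and $b'$ the largest. Over $\FF_p$ there is an exact sequence
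\[
0\to\cO(b)\to\cO(b+1)\oplus\cO(b'-1)\to\cO(b')\to0.
\]
Multiply its class by $s$ and add $U$. This gives a family $V_s$ of skew at most $w$, which over $\Gm$ is constant with fiber $V_1=\cO(b+1)\oplus\cO(b'-1)\oplus U$.

For this family, $\cY$ is the union of the closed subscheme $Y_{V_0}$ and the open subscheme $Y_{V_1}\times\Gm$. The compactly supported cohomology of $\cL^{-1}$ on $\Gm$ is one-dimensional, lies in degree $1$, and has trivial Frobenius action. By Proposition~\ref{vanishing}, the boundary map
\[
H^i_c(Y_{V_0},\Ql)\longrightarrow H^{i+1}_c(Y_{V_1}\times\Gm,\cL^{-1})=H^i_c(Y_{V_1},\Ql)
\]
is an isomorphism for $i\ge2(d+r^2)-w$. It commutes with Frobenius. Repeating this step joins $V_0$ to the unique bundle in $\cV(d)$ of skew at most $1$.
\end{proof}

\section{Counting fields}\label{sec:count}

\subsection{Bounding Betti numbers}
Let $V\in\cV(d)$ have summands of nonpositive degree. Let $Z_V\supset Y_V$ be defined like $Y_V$, but without the smoothness condition. The structure constants of an algebra form a tuple $\mathbf c$ of binary forms in $t_0,t_1$, of degrees $O(d)$. So $Z_V$ is cut out by linear and quadratic equations in an affine space of dimension $O(d)$.

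\begin{theorem}[Wan, Zhang {\cite[\S1.1]{WZ}}]\label{wz}
If $Z\subset\Aff^M_\kappa$ is cut out by polynomials of degree at most $e$, then $\sum_i\dim H^i_c(Z,\Ql)\le3(24e+12)^M$.
\end{theorem}

\begin{lemma}\label{betti}
We have $\sum_i\dim H^i_c(Y_{V,\kappa},\Ql)\le\exp(O(d))$.
\end{lemma}

\begin{proof}
Pull the algebra back to $\Aff^2\setminus\{0\}$. By the Jacobian criterion, its spectrum is singular over a point exactly when the value of $(\mathbf c,\partial_0\mathbf c,\partial_1\mathbf c)$ at that point lies in a certain closed set. This set is defined over $\mathbb Z$ and depends only on $n$. It is stable under scaling each basis vector and under scaling the derivatives, so it is cut out by multihomogeneous polynomials. Substituting $\mathbf c$ into them gives $O(1)$ binary forms $G_i$ of degrees $O(d)$. Their coefficients are polynomials of bounded degree on $Z_V$, and $Y_V$ is the locus where they have no common zero.

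Let $N=2\max_i\deg G_i$. When the $G_i$ have no common zero, the Koszul complex shows that every form of degree $N$ can be written as $\sum U_iG_i$. So the solutions $(\mathbf c,U,U')$ of
\[
\sum U_iG_i=t_0^N,\qquad\sum U_i'G_i=t_1^N
\]
form an affine space bundle over $Y_V$. This bundle is cut out by equations of bounded degree in $O(d)$ variables. Now apply Theorem~\ref{wz}.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}
Let $w\gg d$ be as in Section~\ref{sec:proof}. Let $Y_V^*\subset Y_V$ be the open set with monodromy $S_n$, and put $\alpha(V)=\#\Aut(V)(\FF_q)$. The fields in $\cF(d)$ have no nontrivial automorphisms over $\FF_q(t)$, so
\[
\#\cF(d,V)=\#Y_V^*(\FF_q)/\alpha(V).
\]
We have $\alpha(V)\asymp q^{r^2+h^1(\End V)}$. It follows that the mass $\mathfrak z=\sum_V1/\alpha(V)$ satisfies $\mathfrak z\asymp q^{-r^2}$, and that
\begin{equation}\label{nutail}
\nu\{V\mid\sk(V)>w\}\le\exp(O(d))\,q^{-w}.
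\end{equation}

We also use a crude count. Over $\kappa$ there are at most $n!^N$ smooth degree $n$ covers with a given branch locus of degree $N$, and each has at most $n!$ forms over $\FF_q$. So there are at most $\exp(O(N+1))\,q^N$ covers over $\FF_q$ whose reduced branch locus has degree at most $N$. In particular, $\#\cF(d)\le\exp(O(d))\,q^d$.

\subsubsection{Bundles of skew at most $w$}
Let $V^{\rm bal}$ be the bundle of skew at most $1$, and put $y=\#Y_{V^{\rm bal}}(\FF_q)$. The crude count gives $y\le\exp(O(d))\,q^{d+r^2}$. Suppose $\sk(V)\le w$. Section~\ref{sec:proof} identifies the cohomology of $Y_V$ and $Y_{V^{\rm bal}}$ in degrees at least $2(d+r^2)-w$. By the trace formula, Deligne's bound on weights, and Lemma~\ref{betti},
\[
|\#Y_V(\FF_q)-y|\le\exp(O(d))\,q^{d+r^2-w/2}.
\]
By Lemma~\ref{fullmonodromy}, a point of $Y_V\setminus Y_V^*$ has at most $d-\varepsilon d/2$ branch points. The crude count bounds the number of such $\FF_q$-points by $\exp(O(d))\,q^{d-\varepsilon d/2+r^2(w+1)}$, which is smaller than the error above. Therefore
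\begin{equation}\label{each}
\bigl|\alpha(V)\,\#\cF(d,V)-y\bigr|\le\exp(O(d))\,q^{d+r^2-w/2}.
\end{equation}

\subsubsection{Bundles of skew greater than $w$}
By Proposition~\ref{critical}, the points of $\cH^*$ that are not regular lie in a closed set of dimension at most $d-\varepsilon d/2$. At regular points $\Phi$ is smooth. So if $\sk(V)>w$, the locus in $\cH^*$ with shape $V$ has dimension at most $d-w$. Hence $\dim Y_V^*\le d-w+\dim\Aut(V)$.

The scheme $Y_V^*$ is open in $Z_V$. By B\'ezout's theorem, the degrees of the irreducible components of $Z_V$ sum to at most $\exp(O(d))$. An affine variety of dimension $e$ and degree $b$ has at most $bq^e$ points over $\FF_q$. Since at most $d^r$ bundles occur,
\begin{equation}\label{tail}
\sum_{\sk(V)>w}\#\cF(d,V)\le\exp(O(d))\,q^{d-w}.
\end{equation}

\subsubsection{Conclusion}
Divide \eqref{each} by $\alpha(V)$ and sum over the $V$ of skew at most $w$. With \eqref{nutail} and \eqref{tail}, this gives
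\[
|\#\cF(d)-\mathfrak z\,y|\le\exp(O(d))\,q^{d-w/2}.
\]
Substitute this back into \eqref{each}, and recall that $\nu(V)=1/(\mathfrak z\,\alpha(V))$. For $\sk(V)\le w$ we get
\[
\bigl|\#\cF(d,V)-\nu(V)\,\#\cF(d)\bigr|\le\nu(V)\exp(O(d))\,q^{d-w/2}.
\]
Since $w\gg d$, we can enlarge $p_0$ so that every factor $\exp(O(d))$ above is at most $q^{w/8}$. Choose $\delta>0$ with $\delta d\le w/4$ for all large $d$. This proves the first assertion of Theorem~\ref{main}. Summing over $V$, and using \eqref{nutail} and \eqref{tail} for the bundles of skew greater than $w$, proves the second. \qed

\begin{thebibliography}{99}

\bibitem{AO} D. Abramovich and F. Oort, \emph{Stable maps and Hurwitz schemes in mixed characteristics}, Contemp. Math. \textbf{276} (2001).

\bibitem{Artin} M. Artin, \emph{Algebraic approximation of structures over complete local rings}, Publ. Math. IH\'ES \textbf{36} (1969).

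\bibitem{BBD} A. Beilinson, J. Bernstein, and P. Deligne, \emph{Faisceaux pervers}, Ast\'erisque \textbf{100} (1982).

\bibitem{BH} M. Bhargava and P. H, \emph{The equidistribution of lattice shapes of rings of integers in cubic, quartic, and quintic number fields}, Compos. Math. \textbf{152} (2016), 1111--1120.

\bibitem{BHH} I. Biswas, V. Heu, and J. Hurtubise, \emph{Isomonodromic deformations of logarithmic connections and stability}, Math. Ann. \textbf{366} (2016).

\bibitem{Deo} A. Deopurkar, \emph{Compactifications of Hurwitz spaces}, Int. Math. Res. Not. (2014).

\bibitem{DP} A. Deopurkar and A. Patel, \emph{The Picard rank conjecture for the Hurwitz spaces of degree up to five}, Algebra Number Theory \textbf{9} (2015).

\bibitem{DW} V. Drinfeld and J. Wang, \emph{On a strange invariant bilinear form on the space of automorphic forms}, Selecta Math. \textbf{22} (2016).

\bibitem{ES} J. Ellenberg and M. Shusterman, \emph{Averages of arithmetic functions over conductors of function fields}, arXiv:2601.01242.

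\bibitem{EVW} J. Ellenberg, A. Venkatesh, and C. Westerland, \emph{Homological stability for Hurwitz spaces and the Cohen--Lenstra conjecture over function fields}, Ann. of Math. \textbf{183} (2016).

\bibitem{FV} M. Fried and H. V\"olklein, \emph{The inverse Galois problem and rational points on moduli spaces}, Math. Ann. \textbf{290} (1991).

\bibitem{HN} G. Harder and M. S. Narasimhan, \emph{On the cohomology groups of moduli spaces of vector bundles on curves}, Math. Ann. \textbf{212} (1975).

\bibitem{Keel} S. Keel, \emph{Basepoint freeness for nef and big line bundles in positive characteristic}, Ann. of Math. \textbf{149} (1999).

\bibitem{LL1} A. Landesman and I. Levy, \emph{Homological stability for Hurwitz spaces and applications}, arXiv:2503.03861.

\bibitem{LL2} A. Landesman and I. Levy, \emph{The stable homology of Hurwitz modules and applications}, arXiv:2510.02068.

\bibitem{LLitt} A. Landesman and D. Litt, \emph{Geometric local systems on very general curves and isomonodromy}, J. Amer. Math. Soc. \textbf{37} (2024).

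\bibitem{Ma} Z. Y. Ma, \emph{Optimal homological vanishing: cancellation of character sums and Patterson's conjecture over $\FF_q[t]$}, arXiv:2606.26440.

\bibitem{SS} W. Sawin and M. Shusterman, \emph{M\"obius cancellation on polynomial sequences and the quadratic Bateman--Horn conjecture over function fields}, arXiv:2008.09905.

\bibitem{Terr} D. Terr, \emph{The distribution of shapes of cubic orders}, Ph.D. thesis, University of California, Berkeley, 1997.

\bibitem{VV} R. Vakil and S. Vemulapalli, \emph{Tschirnhausen bundles of covers of the projective line}, arXiv:2410.22531.

\bibitem{Vem} S. Vemulapalli, \emph{The successive minima of lattices arising from orders in low degree number fields}, arXiv:2404.18985.

\bibitem{WZ} D. Wan and D. Zhang, \emph{Betti number bounds for varieties and exponential sums}, arXiv:2501.12623.

\bibitem{Zhao} Y. Zhao, \emph{On sieve methods for varieties over finite fields}, Ph.D. thesis, University of Wisconsin--Madison, 2013.

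\end{thebibliography}

\end{document}
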